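\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\V}{\mathcal{V}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Pone}{\mathbb{P}^1}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\sus}{\Sigma^\infty_+}
\newcommand{\bl}{\bullet}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Cell}{Cell}
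\DeclareMathOperator{\Wt}{Wt}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\begin{abstract}
We compute the cofiber of multiplication by the affine line on the scissors congruence spectrum of varieties over a field of characteristic $0$. It is a wedge, indexed by stable birational classes, of suspension spectra of classifying spaces of stable birational automorphism groups. On $\pi_0$ this is the theorem of Larsen and Lunts. We also present the spectrum of varieties, with $\Gm$ inverted, in terms of smooth projective varieties and torus actions, and we show that the $K$-groups of complex varieties have uncountable rank in every degree.
\end{abstract}

\title{Torus Actions and the Cofiber of the Lefschetz Motive}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

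In \cite{Z1} Zakharevich showed that the cofiber of a map of scissors congruence spectra is the $K$-theory of an explicit bar construction. This formula was carried over to assemblers in \cite{Z2} and applied to varieties in \cite{Z3}. Cutting varieties over a field $k$ into locally closed pieces gives a spectrum $K(\V)$ whose $\pi_0$ is the Grothendieck ring. Multiplication by the affine line gives a self-map $\LL$ of $K(\V)$, and the central object of \cite{Z3} is its cofiber $K(\V)/\LL$. In characteristic $0$, Larsen and Lunts \cite{LL} proved that $\pi_0$ of this cofiber is free abelian on the set $SB$ of stable birational classes of varieties. Its $\pi_1$ maps onto the annihilator of $\LL$, which is nonzero by Borisov \cite{Bo}, and \cite{Z3} raises the problem of describing this annihilator.

The bar construction models the cofiber but does not determine its homotopy type. The layers of the dimension filtration on $K(\V)$ are known \cite[Theorem A]{Z3}, but they are attached to one another nontrivially \cite{LS}. On $\pi_0$ one gets around this with weak factorization \cite{AKMW}, which joins any two smooth projective models of a function field by a path of blowups. For higher homotopy groups one would have to know that the space of such paths is contractible. As far as we know, no higher homotopy group of $K(\V)/\LL$ has been identified.

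In this paper we determine the whole cofiber. For a connected smooth variety $X$ write
$$\Bir_\infty(X)=\colim_n \Bir(X\times \A^n).$$
Thus $\Bir_\infty(\mathrm{pt})$ is the union of the Cremona groups. All groups of automorphisms are considered discrete.

\begin{theorem}\label{thm:main}
Let $k$ be a field of characteristic $0$. There is an equivalence of spectra
$$K(\V)/\LL\ \simeq \bigvee_{[X]\in SB}\sus B\Bir_\infty(X).$$
If $X$ is smooth and projective, it identifies the natural map $\sus B\Aut(X)\to K(\V)/\LL$ with the map induced by $\Aut(X)\to\Bir_\infty(X)$.
\end{theorem}

The proof is completed in section \ref{sec:cofiber}, where we also express the annihilator of $\LL$ as a quotient of $\bigoplus_{SB}\Bir_\infty(X)^{\mathrm{ab}}$.

The main step is a presentation of $K(\V)$ by smooth projective varieties, in the spirit of Bittner's presentation \cite{Bi} of its $\pi_0$. The generators are \textsl{cells}: smooth varieties which a $\Gm$-action contracts onto a projective variety. The relations are Bia{\l}ynicki-Birula decompositions, and the higher relations come from actions of larger tori.

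\begin{theorem}\label{thm:presentation}
Let $\C_n$ be the groupoid of cells with $n$ further compatible $\Gm$-actions, as in definition \ref{def:cell}. The spectra $\sus\C_n$ form a simplicial spectrum whose $0$-th face map is the Bia{\l}ynicki-Birula decomposition. The forgetful map
$$|\sus\C_\bl|\longrightarrow K(\V)$$
becomes an equivalence after inverting $[\Gm]=[\Pone]-2$.
\end{theorem}

This is the case $m=0$ of proposition \ref{prop:presentation}. Earlier constructions of nonzero classes in the higher $K$-groups of varieties \cite{CWZ,BGN} use cohomological realizations. Theorem \ref{thm:main} instead splits off entire automorphism groups:

\begin{proposition}\label{prop:summand}
The spectrum $\bigvee_X\sus B\Aut(X)$ is a wedge summand of $K(\V)$, where $X$ ranges over the isomorphism classes of connected smooth projective varieties containing no rational curve over $\bar k$. If $k=\mathbb C$ then $K_n(\V)$ has uncountable rank for every $n\geq 0$.
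\end{proposition}

We borrow several ideas. Comparing birational models through a $\Gm$-action is due to Morelli and W{\l}odarczyk \cite{Mo,Wl}, and the cobordism in lemma \ref{lem:cobordism} is the one constructed in \cite{AKMW}. Our use of these is to replace weak factorization by a contractibility statement, proposition \ref{prop:contractible}. The shape of theorem \ref{thm:main} is suggested by Bittner's duality \cite{Bi}, whose graded form \cite{Bu} exchanges $\LL$ with the shift in the dimension filtration. In our proof the role of this duality is played by inverting a $\Gm$-action.

The paper is laid out as follows. Section 2 fixes conventions and collects facts about torus actions. Section 3 replaces each side of theorem \ref{thm:main} by a larger simplicial model, and section 4 defines cells and relates the two models through them. Section 5 proves the contractibility statement, from which section 6 deduces theorem \ref{thm:presentation}. Section 7 assembles these results and gives the applications. Two technical lemmas are proved in an appendix.

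\section{Preliminaries}

\subsection{Notation}

Throughout, $k$ has characteristic $0$. A variety is a reduced quasi-projective $k$-scheme, and a subvariety is locally closed. All tori are split. A \textsl{cocharacter} of a variety is a $\Gm$-action on it; if $\mu$ is a cocharacter of $S$ then $S^\mu$ is its fixed locus. Commuting cocharacters are added. Weights are always counted with multiplicity.

We identify a category with its classifying space, and mark simplicial objects with a dot. Our simplicial groupoids are built by passing to subvarieties, products and disjoint unions. The simplicial identities hold up to the unique isomorphisms compatible with the maps to the original variety. These are automatically coherent, and we suppress them.

\subsection{Torus actions}\label{sec:tori}

A cocharacter $\mu$ \textsl{contracts} $S$ if the action extends to a morphism $\A^1\times S\to S$. Evaluating at $0$ then gives the \textsl{limit map} $S\to S^\mu$. We use three standard results.

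\begin{enumerate}
\item[(R)] Varieties have projective resolutions of singularities which are isomorphisms over the smooth locus and commute with smooth morphisms \cite[Theorem 3.36]{Ko}. In particular they commute with open immersions, and torus actions lift to them.
\item[(S)] A smooth variety with a torus action embeds equivariantly in the projective space of a representation \cite{Su}. By (R) it therefore has a smooth projective equivariant completion.
\item[(B)] The fixed locus of a torus on a smooth variety $S$ is smooth. If $F$ is a component of $S^\mu$, the points whose limit as $t\to 0$ exists and lies in $F$ form a smooth subvariety, the \textsl{attracting set} of $F$. It is contracted by $\mu$, and its tangent bundle along $F$ is the sum of the nonnegative weight spaces. If $\mu$ contracts $S$ then the limit map is a Zariski locally trivial bundle of affine spaces. The trivializations may be chosen so that $\mu$, and any given torus which commutes with $\mu$ and fixes $S^\mu$ pointwise, act linearly on the fiber \cite{BB,He}.
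\end{enumerate}

If $S$ is smooth, connected and projective, the \textsl{sink} of $\mu$ is the component of $S^\mu$ with dense attracting set. The \textsl{source} of $\mu$ is the sink of $-\mu$; it is the only component which equals its attracting set. We will often use the following two remarks about a variety $S$ contracted by $\mu$. A $\mu$-stable open subset which contains a point of $S^\mu$ contains the whole fiber over that point. A $\mu$-stable projective subvariety lies in $S^\mu$, because the fibers are affine.

Let a torus $T$ act on a connected smooth variety $Y$. For an irreducible $T$-stable subvariety $Z$ let $H_Z$ be the largest subtorus acting trivially on $Z$. The \textsl{complexity} of $Z$ is
$$c(Z)=\dim Z-\dim T+\dim H_Z.$$
A \textsl{face} of $Y$ is a closed irreducible $T$-stable subvariety $Z$ with $c(Z)=c(Y)$. Its \textsl{interior} $Z^\circ$ is the complement in $Z$ of all smaller faces. The faces of a face $Z$ are the faces of $Y$ contained in $Z$.

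\begin{lemma}\label{lem:faces}
\mbox{}
\begin{enumerate}
\item We always have $c(Z)\leq c(Y)$. The faces are exactly those components of fixed loci $Y^H$ of subtori for which the weights of $H$ on the normal bundle are linearly independent. In particular they are smooth and finite in number.
\item $Y$ is the disjoint union of the interiors of its faces.
\item If $Y'\subseteq Y$ is a connected smooth $T$-stable subvariety and $Z$ is a face of $Y$, then every component of $Z\cap Y'$ is a face of $Y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z'$ be the component of $Y^{H_Z}$ containing $Z$. A subtorus of $H_Z$ acts trivially on $Y$ exactly when it acts trivially on the normal bundle of $Z'$. The normal weights therefore span a lattice of rank $r=\dim H_Z-\dim H_Y$, and
$$c(Y)-c(Z)=(\dim Z'-\dim Z)+(\operatorname{codim}Z'-r).$$
Both terms are nonnegative, and the second vanishes exactly when the weights are independent. Weights which are independent on a subtorus of $H_Z$ are independent on $H_Z$, and by (S) only finitely many subtori occur as $H_Z$. This proves (1).

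For (2) it suffices to show that a component of the intersection of two faces $Z_1,Z_2$ is a face. It is a component of the fixed locus of $H_{Z_1}H_{Z_2}$. Each of its normal weights is nontrivial on some $H_{Z_i}$, and those which are nontrivial on $H_{Z_i}$ are independent there. Restricting a linear relation to $H_{Z_1}$ and to $H_{Z_2}$ shows that it is trivial.

Finally, a component of $Z\cap Y'$ is a component of $(Y')^{H_Z}$ whose normal weights are among those of $Z$. This gives (3).
\end{proof}

\subsection{$K$-theory and local equivalences}

For a symmetric monoidal category $\G$ we write $K(\G)$ for Segal's spectrum \cite{Se}. This construction commutes with geometric realization and takes sums of functors to sums of maps. The $K$-theory of the free symmetric monoidal groupoid on a groupoid $\C$ is $\sus\C$. Thus we can define a map $\sus\C\to\sus\C'$ by naturally assigning to each object of $\C$ a finite, possibly empty, disjoint union of objects of $\C'$.

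Let $\V$ be the groupoid of smooth varieties and piecewise isomorphisms, under disjoint union. The spectrum of \cite{Z3} is the $K$-theory of the category of finite tuples of varieties and their decompositions. Every variety has a smooth stratification, and two stratifications have a common refinement, so by Quillen's Theorem A \cite{Qu} that spectrum is equivalent to $K(\V)$.

All spectra below carry a self-map $p$, given by the product with $\Pone$ with trivial actions, and all of our maps commute with it. On $K(\V)$ we have $p=\LL+1$. We call a map a \textsl{local equivalence} if it induces an isomorphism on homotopy groups after inverting all $f\in\Z[p]$ with $f(1)=\pm1$. Localization is exact. Hence a levelwise local equivalence of simplicial spectra realizes to a local equivalence, and a map of exhaustively $\mathbb N$-filtered spectra is a local equivalence if it is one on each layer. We call a spectrum \textsl{local} if $p-1$ acts nilpotently on its homotopy groups. A local equivalence between local spectra is an equivalence.

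\section{Towers}

The bar construction for $K(\V)/\LL$ makes only the trivial line bundle null. In this section we enlarge it so that every bundle of affine spaces with a contraction becomes null, and show that this does not change its homotopy type. We treat the birational side at the same time.

\begin{definition}
A \textsl{tower} of height $m$ is a smooth variety $S$ with commuting cocharacters $\lambda_1,\ldots,\lambda_m$, each of which contracts $S$, such that $S^{\lambda_1}\supseteq\cdots\supseteq S^{\lambda_m}$. Its \textsl{base} is $Y=S^{\lambda_m}$, or $Y=S$ if $m=0$. For $Z\subseteq Y$ we write $S|_Z$ for the preimage of $Z$ under the limit map.

Let $T$ be a torus, and consider towers with a $T$-action commuting with the $\lambda_i$. They form a groupoid $\V_m^T$, whose morphisms are equivariant isomorphisms defined piecewise over $T$-stable stratifications of the bases. The connected ones form a groupoid $\B_m^T$, whose morphisms are equivariant isomorphisms defined over dense open subsets of the bases. When $T$ is trivial we omit it.
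\end{definition}

Thus $\V_0=\V$, and $\B=\B_0$ is the groupoid of birational maps. Set
$$Q_m=K(\V_m)\qquad\hbox{and}\qquad R_m=\sus\B_m.$$
These are simplicial spectra. For $i>0$ the face $d_i$ omits $\lambda_i$ and the degeneracy $s_i$ repeats it, while $s_0$ inserts a trivial cocharacter at the front. On $Q_\bl$ the face $d_0$ keeps the components of $S$ on which $\lambda_1$ is trivial. On $R_\bl$ it replaces $S$ by $S^{\lambda_1}$. In both cases $\lambda_1$ is then omitted.

For $1\leq j\leq m+1$ let $\A^1_j$ be the line on which $\lambda_i$ has weight $0$ for $i<j$ and weight $1$ for $i\geq j$. The towers $Y\times\A^1_j$ with $j\leq m$, together with the towers with trivial actions, define a simplicial map into $Q_\bl$ from a spectrum with $m+1$ copies of $K(\V)$ in degree $m$. Up to the order of the vertices this is the bar construction of \cite{Z1,Z2} for the map $\LL$, so we get a map $K(\V)/\LL\to|Q_\bl|$.

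The same towers define a map $\sus\B_\infty\to|R_\bl|$, where $\B_\infty$ is the homotopy coequalizer of the identity and $-\times\A^1$ on $\B$. The latter functor raises dimension by one, so $\B_\infty$ is a telescope, and
\begin{equation}\label{eq:telescope}
\B_\infty\simeq\coprod_{[X]\in SB}B\Bir_\infty(X).
\end{equation}

Along each component of the base, the normal bundle of a tower has a multiset $w$ of weights. Each has the form $(0,\ldots,0,w_j,\ldots,w_m)$ with $j\leq m$ and $w_j,\ldots,w_m>0$. Let $a=|w|$ be the \textsl{rank}, and let $G_w$ be the automorphism group of the multigraded algebra $k[x_1,\ldots,x_a]$ with these weights. By (B), a tower with weights $w$ amounts to a locally trivial $G_w$-torsor over its base.

For an algebraic group $G$, let $\V(G)$ and $\B(G)$ be defined like $\V$ and $\B$, using varieties equipped with a piecewise trivial $G$-torsor. We need the layers of the complexity filtration on these groupoids. When there is no torus, complexity is dimension, and for $\V$ the following is \cite[Theorem A]{Z3}.

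\begin{lemma}\label{lem:layers}
Filter $K(\V_m^T)$ by the largest complexity of a component of the base. The $c$-th layer is $\sus\B_m^T(c)$, where $\B_m^T(c)\subseteq\B^T_m$ consists of the towers whose base has complexity $c$. The quotient map sends a tower to its restrictions to the faces of complexity $c$. The same holds for $\V(G)$ and $\B(G)$.
\end{lemma}

The proof is in appendix \ref{app}.

\begin{lemma}\label{lem:forget}
The maps $K(\V(G_w))\to K(\V)$ and $\sus\B(G_w)\to\sus\B$ which forget the torsor are local equivalences.
\end{lemma}

\begin{proof}
Write $E(G)$ for either $K(\V(G))$ or $\sus\B(G)$. Taking the linear part maps $G_w$ onto a product of general linear groups, with unipotent kernel. Let $T_w$ be the diagonal torus and let $B_w$ be the preimage of the triangular matrices. Trivial torsors give a section $E(1)\to E(G_w)$ of the forgetful map. It therefore suffices to show that each of
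$$E(1)\longrightarrow E(T_w)\longrightarrow E(B_w)\longrightarrow E(G_w)$$
is surjective on localized homotopy groups.

The middle map is an equivalence. By lemma \ref{lem:layers} it is enough to show that $T_w(\kappa)\to B_w(\kappa)$ is a homology isomorphism for every field $\kappa\supseteq k$, which is the usual ``center kills'' argument. The Lie algebra of the unipotent radical $N$ of $B_w$ is spanned by derivations $x^\alpha\partial/\partial x_j$, where $x^\alpha$ either has degree at least $2$ or is a variable $x_i$ with $i>j$. The element $\gamma\in T_w(k)$ which multiplies $x_i$ by $2^{a+i}$ scales each of these by a positive power of $2$. So for $q>0$ the group $H_q(N(\kappa);\Z)$ is a rational vector space, with a finite filtration on whose quotients $\gamma$ acts by positive powers of $2$. Thus $\gamma-1$ is invertible on it. As $\gamma$ is central in $T_w(\kappa)$, the homology of $T_w(\kappa)$ with these coefficients vanishes, as required.

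Now let $(H,G)$ be $(1,T_w)$ or $(B_w,G_w)$. Then $G/H$ is a torus or a product of flag varieties. Let $\theta$ be the self-map of $E(G)$ which sends a torsor $P\to Y$ to its pullback to $P/H$. This pullback has a canonical reduction to $H$, which is piecewise trivial by the Bruhat decomposition. Hence $\theta$ factors through $E(H)$, and it suffices to show that $\theta$ is a local equivalence.

Every object has a trivialization, piecewise or generic as the case may be. So $E(G)$ is the realization of the simplicial spectrum which in degree $n$ is built from objects with $n+1$ chosen trivializations, and $\theta$ acts on this simplicial spectrum. In each degree the first trivialization identifies $\theta$ with the product with $G/H$. In the birational case this is $p^{\dim G/H}$. In the other case it is $(p-2)^a$, or else the Poincar\'e polynomial of a product of flag varieties evaluated at $p-1$. All of these polynomials have value $\pm1$ at $p=1$.
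\end{proof}

\begin{proposition}\label{prop:towers}
The maps $K(\V)/\LL\to|Q_\bl|$ and $\sus\B_\infty\to|R_\bl|$ are equivalences, and all four spectra are local.
\end{proposition}

\begin{proof}
Each of the two sources is the cofiber of a self-map which acts on homotopy groups as $\pm(p-1)$, so $(p-1)^2$ kills its homotopy groups. Number the $m$-simplices of $\Delta^1$ by the position $j\in\{0,\ldots,m+1\}$ of their first $1$. Sending $(S,j)$ to $S\times\A^1_j$ for $j\geq1$, and $(S,0)$ to $\emptyset$, is a simplicial homotopy on $Q_\bl$ from $p-1$ to zero. Sending $(S,0)$ to $S$ instead gives a homotopy on $R_\bl$ from $p$ to the identity. Thus all four spectra are local, and it suffices to show that the maps are local equivalences.

We filter by rank, which no structure map increases. Let $\mathsf W$ be the pointed simplicial set whose non-basepoint $m$-simplices are the weights $(0,\ldots,0,w_j,\ldots,w_m)$ described above. Its face $d_i$ omits the $i$-th entry for $i>0$, and $d_0$ omits the first entry. The result is the basepoint if no positive entry remains, or if $d_0$ has omitted a positive entry.

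In the $a$-th layer of $Q_\bl$ or $R_\bl$, a face map either preserves the base and acts on the $a$ weights in this way, or it is zero. Passing to the base therefore maps this layer to
$$E(1)\wedge(\mathsf W^{\wedge a}/\Sigma_a),$$
and by lemma \ref{lem:forget} this is a levelwise local equivalence. The weights with all entries $0$ or $1$ form a copy of $S^1$ in $\mathsf W$. Replacing the positive entries by $1$ from a given position on deformation retracts $\mathsf W$ onto it. So $|\mathsf W^{\wedge a}/\Sigma_a|$ is equivalent to the one-point compactification of $\mathbb R^a/\Sigma_a\cong\mathbb R\times[0,\infty)^{a-1}$, which is contractible for $a\geq2$. The layers $a=0$ and $a=1$ give $E(1)$ and $E(1)\wedge S^1$, and these are exactly the two layers of the source.
\end{proof}

\section{Cells}

We now resolve $Q_\bl$ and $R_\bl$ by cells, and show that the two resolutions have the same realization. Call a sequence of numbers \textsl{one-signed} if it consists of some zeros followed by terms which are all positive or all negative. Either part may be empty.

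\begin{definition}\label{def:cell}
An \textsl{$n$-cell} is a connected smooth variety $S$ with commuting cocharacters $\mu_0,\ldots,\mu_n$ such that
\begin{enumerate}
\item $\mu_0$ contracts $S$, and $S^{\mu_0}$ is projective;
\item at every geometric point fixed by all of the $\mu_i$, every weight $(w_0,\ldots,w_n)$ of the tangent space is one-signed.
\end{enumerate}
Let $\C_{m,n}^T$ be the groupoid of $n$-cells equipped with the structure of a tower of height $m$ and an action of $T$, where all of the actions commute. Its morphisms are equivariant isomorphisms. We write $\C_n=\C_{0,n}$.
\end{definition}

Since $S^{\mu_0}$ is projective, it lies in the base of the tower. Every component of the common fixed locus of $\mu_0$ and some of the other $\mu_i$ is projective, and so contains a geometric point fixed by all of them. Weights are constant along components. Therefore omitting $\mu_i$ for some $i>0$ again gives a cell.

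\begin{lemma}\label{lem:refine}
Let $S$ be an $n$-cell with $n\geq1$, and let $F=S^{\mu_0}$. Then $S^{\mu_1}\subseteq F$, and the $\mu_1$-attracting sets of $S$ are the preimages of those of $F$. They partition $S$, and each is an $(n-1)$-cell for $\mu_1,\ldots,\mu_n$. If $n\geq2$, their $\mu_2$-attracting sets are the $\mu_2$-attracting sets of $S$.
\end{lemma}

\begin{proof}
Let $F'$ be a component of $F^{\mu_1}$, and let $F^+$ be its attracting set in $F$. By condition (2), $\mu_1$ has positive weights on the normal bundle of $F$ along $F'$. So $F'$ is a component of $S^{\mu_1}$, and its attracting set $S'$ in $S$ has the same dimension as the preimage of $F^+$. It lies in that preimage, and is therefore open in it. As $S'$ is $\mu_0$-stable and contains $F^+$, it is the whole preimage.

Since $F$ is projective these preimages partition $S$, so $\mu_1$ has no other fixed points. Both conditions pass to $S'$. Applying what we have proved to $S'$ shows that its points have $\mu_2$-limits in $F'$, which gives the last statement.
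\end{proof}

We define two bisimplicial spectra with the same terms,
$$\hat Q_{m,n}=\hat R_{m,n}=\sus\C_{m,n}.$$
In the $m$-direction we use the structure maps of $Q_\bl$ and of $R_\bl$, respectively. In the $n$-direction the degeneracies repeat a cocharacter, and $d_i$ omits $\mu_i$ for $i>0$. The face $d_0$ omits $\mu_0$. On $\hat Q$ it replaces $S$ by the disjoint union of all of its $\mu_1$-attracting sets, and on $\hat R$ it replaces $S$ by the dense one.

By lemma \ref{lem:refine} these attracting sets are the restrictions of the tower $S$ to the strata of a stratification of its base. It follows that the simplicial identities hold, that the two directions commute, and that forgetting the $\mu_i$ gives maps
\begin{equation}\label{eq:augment}
|\hat Q_{m,\bl}|\longrightarrow Q_m\qquad\hbox{and}\qquad|\hat R_{m,\bl}|\longrightarrow R_m
\end{equation}
which are simplicial in $m$. When we write $\C^T_{m,\bl}$ as a simplicial groupoid, $d_0$ is the dense attracting set.

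\begin{proposition}\label{prop:flip}
The spectra $|\hat Q_{\bl,\bl}|$ and $|\hat R_{\bl,\bl}|$ are equivalent and local.
\end{proposition}

\begin{proof}
Let $\PP_n\subseteq\C_n$ consist of the cells with $\mu_0$ trivial, which are smooth projective varieties with cocharacters $\mu_1,\ldots,\mu_n$. We get two simplicial groupoids, $\PP^{\mathrm{so}}_\bl$ and $\PP^{\mathrm{si}}_\bl$, by letting $d_0$ pass to the source or to the sink of $\mu_1$. Replacing every $\mu_i$ by $-\mu_i$ is an isomorphism between them.

Map $\hat Q_{m,n}$ to $\sus\PP^{\mathrm{so}}_n$ by keeping a cell if $\mu_0$ is trivial and discarding it otherwise. This commutes with $d_0$ in the $n$-direction, because the source is the only attracting set on which $\mu_1$ acts trivially. Now fix $n$. If $\mu_0$ is trivial then so are all $\lambda_i$, so these cells contribute the constant object $\sus\PP_n$. On the remaining cells, appending $\lambda_{m+1}=\mu_0$ is an extra degeneracy which contracts them to the basepoint. Thus $|\hat Q_{\bl,\bl}|\simeq\sus|\PP^{\mathrm{so}}_\bl|$.

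Map $\hat R_{m,n}$ to $\sus\PP^{\mathrm{si}}_n$ by sending $S$ to $S^{\mu_0}$. This is simplicial by lemma \ref{lem:refine}. For fixed $n$, the inclusion $\PP_n\subseteq\C_{0,n}$ and the operation of appending $\mu_0$ are extra degeneracies for this augmentation. Thus $|\hat R_{\bl,\bl}|\simeq\sus|\PP^{\mathrm{si}}_\bl|$.

For $j\geq1$ let $\Pone_j$ be the projective line on which $\mu_i$ acts trivially for $i<j$ and in the standard way for $i\geq j$. Sending $(X,j)$ to $X\times\Pone_j$ and $(X,0)$ to $X$ is a homotopy from $p$ to the identity on $\PP^{\mathrm{si}}_\bl$. So these spectra are local.
\end{proof}

\section{Models}\label{sec:models}

It remains to study the maps (\ref{eq:augment}). In this section we show that the space of cells in a given birational class is stably contractible.

Fix $m$ and $y\in\B_m^T$. A \textsl{model} of $y$ is a connected tower with $T$-action, together with an isomorphism to $y$ in $\B^T_m$. Models have no automorphisms, so the homotopy fiber of $\C_{m,\bl}^T\to\B_m^T$ over $y$ is the simplicial set $\Mod^T(y)$ of isomorphism classes of models equipped with the structure of a cell. Let $T_N=\Gm^N$ act on $(\Pone)^N$ in the standard way, and set
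$$y_N=y\times(\Pone)^N,\qquad\Mod_\infty^T(y)=\colim_N\Mod^{T\times T_N}(y_N).$$
The transition maps take the product with $\Pone$, on which the $\lambda_i$ and $\mu_i$ act trivially.

\begin{proposition}\label{prop:contractible}
The simplicial set $\Mod_\infty^T(y)$ is weakly contractible.
\end{proposition}

We first consider cells whose cocharacters lie in a single torus. Let $D'\subseteq D$ be tori, let $y\in\B_m^D$, and suppose that $\lambda_1,\ldots,\lambda_m$ are given by cocharacters of $D'$. Let $\Mod(y;D',D)$ be the simplicial set of $D$-equivariant models together with cocharacters $\mu_0,\ldots,\mu_n$ of $D'$ which make them cells. Let $\M(y;D',D)$ be the poset, under open inclusion, of those $D$-equivariant models which some cocharacter of $D'$ contracts onto a projective variety. A simplex of $\Mod(y;D',D)$ determines the chain of dense attracting sets of $\mu_0,\ldots,\mu_n$.

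\begin{lemma}\label{lem:poset}
The resulting map $\Mod(y;D',D)\to\M(y;D',D)^{\mathrm{op}}$ is a weak equivalence.
\end{lemma}

This is a subdivision argument, which we give in appendix \ref{app}.

For any connected smooth $D$-variety $O$, let $\Cell(O)$ be the poset of nonempty open subsets which some cocharacter $\mu$ of $D'$ contracts onto a projective variety. Such a subset is the attracting set of a projective component of $O^\mu$, so it is $D$-stable.

\begin{lemma}\label{lem:cellposet}
\mbox{}
\begin{enumerate}
\item If a cocharacter $\nu$ of $D'$ contracts $O$, then taking preimages gives $\Cell(O^\nu)\cong\Cell(O)$.
\item If $O\to O'$ is a proper dominant equivariant map of connected smooth varieties, then $\Cell(O)\simeq\Cell(O')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S\in\Cell(O)$ be contracted by $\mu$ onto $F$. Then $F\subseteq O^\nu$. The limit map of $\nu$ commutes with $\mu$ and fixes $F$, so it carries $S$ into $S\cap O^\nu$. Since $S$ is open and $\nu$-stable, it is the preimage of $S\cap O^\nu$, and this lies in $\Cell(O^\nu)$. Conversely, let $\mu$ contract $S'\in\Cell(O^\nu)$ onto $F$. For large $C$ the cocharacter $\mu+C\nu$ has positive weights on the normal bundle of $F$ in $O$. The attracting set of $F$ then lies in $\Cell(O)$ and meets $O^\nu$ in $S'$. This proves (1).

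For (2), choose a smooth equivariant completion $W\subseteq\mathbb P(V)$ of $O$ which lies in no hyperplane. Let $\Delta$ be the convex hull of the weights of $D'$ on $V$. The dense attracting set of $\mu$ in $W$ is the locus where some coordinate does not vanish whose weight lies on the face of $\Delta$ minimizing $\mu$. So $\Cell(W)$ is the poset of nonempty faces of $\Delta$, and $\Cell(O)$ is the face poset of a subcomplex.

Let $C(O)$ be the union of the relative interiors of the normal cones of the faces in this subcomplex. It is an open set of real cocharacters. The subcomplex is covered by its closed faces, and $C(O)$ is covered by the open stars of the corresponding cones. The two covers have the same nerve, and their nonempty intersections are contractible. Hence $\Cell(O)\simeq C(O)$.

An integral $\mu$ lies in $C(O)$ exactly when the generic point of $O$ has a $\mu$-limit whose closure is projective. By properness this holds for $O$ if and only if it holds for $O'$. Both sets are unions of relatively open rational cones, so $C(O)=C(O')$.
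\end{proof}

The next lemma is the geometric heart of the proof. It constructs birational cobordisms for a whole finite poset of models at once.

\begin{lemma}\label{lem:cobordism}
The poset $\M=\M(y;D',D)$ is nonempty. The map
$$-\times\Pone:\M\longrightarrow\M'=\M(y_1;D'\times\Gm,D\times\Gm)$$
is null-homotopic on every finite subposet.
\end{lemma}

\begin{proof}
Write $\lambda=\lambda_m$, or $\lambda=0$ if $m=0$. In a smooth projective equivariant completion of $y$, the dense attracting set of $\lambda$ is a tower, since the weights of the $\lambda_i$ along its base are the same as in $y$. It lies in $\M$.

Now let $\mathcal A\subseteq\M$ be finite and nonempty. Choose a $D$-equivariant model $U$ which is open in every $S\in\mathcal A$, and let $t$ be the coordinate on $\Pone$.

\smallskip
\textsl{Good families.}
Let $O$ be a connected smooth $(D\times\Gm)$-variety containing $U\times\Gm$ as an open subset. Let $O^+$ be the dense attracting set of $\lambda$ in $O$. As above, $O^+$ is a model of $y_1$. By lemma \ref{lem:cellposet}(1), $\Cell(O^+)$ is a subposet of $\M'$, and it grows with $O$. Call $O$ \textsl{good} if $\Cell(O^+)$ is weakly contractible. This holds in the following three cases, where in (b) and (c) the map to $S\in\mathcal A$ extends the projection $U\times\Gm\to U$.
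\begin{enumerate}
\item[(a)] $O$ is projective. Then $O^+$ is the largest element of $\Cell(O^+)$.
\item[(b)] $O$ is proper over $S$. Then the base of $O^+$ is proper and dominant over the base of $S$. By lemma \ref{lem:cellposet} we have $\Cell(O^+)\simeq\Cell(S)$, which has a largest element.
\item[(c)] $O$ is a line bundle over a smooth variety proper over $S$, and $\Gm$ scales the fibers. The base of $O^+$ is contracted by $\Gm$ or its inverse onto its zero section, and we conclude as in (b).
\end{enumerate}
A \textsl{good family} assigns to each $S\in\mathcal A$ a good $O_S$, so that $S'\subseteq S$ implies that $O_{S'}$ is open in $O_S$. It determines a homotopy class
$$\mathcal A\xleftarrow{\ \simeq\ }\hocolim_{S\in\mathcal A}\Cell(O_S^+)\longrightarrow\M'.$$
If one good family is contained in another then they determine the same class. The family $S\times\Pone$ determines the map in the statement, and a constant family determines a null-homotopic map. So it suffices to join $S\times\Pone$ to a constant family by a zigzag of inclusions.

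\smallskip
\textsl{A dominating model.}
Choose a projective equivariant completion $\bar S$ of each $S\in\mathcal A$, and let $X$ be the resolution of the closure of $U$ in $\prod\bar S$. Then $X$ is smooth and projective, contains $U$, and maps to each $\bar S$. Let $X_S\subseteq X$ be the preimage of $S$.

Embed $X$ equivariantly in a projective space with coordinates $z_0,\ldots,z_r$ which are eigenvectors for $D$, and with $z_0$ not identically zero on the base of $U$. The locus $z_0\neq0$ is open and $\lambda$-stable. So after shrinking the base of $U$ we may assume that the functions $f_i=z_i/z_0$ are regular on $U$.

On each $S\in\mathcal A$, let $I$ be the fractional ideal generated by $f_0=1,f_1,\ldots,f_r$, and let $J$ be its reflexive hull. As $S$ is smooth, $J$ is invertible. The ideals $\OO\subseteq I\subseteq J$ are $D$-invariant, agree on $U$, and are compatible with the inclusions in $\mathcal A$. The blowup $\Bl_IS$ is the closure of the graph of $S\dashrightarrow X$, which is $X_S$.

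\smallskip
\textsl{The cobordisms.}
For $J'\in\{\OO,I,J\}$ let $\Pi(J')$ be the $\Pone$-bundle over $\Bl_{J'}S$ with fiber coordinate $t/j'$, where $j'$ is a local generator of $J'$. Let $\Pi_0(J')$ be the complement of its section at $\infty$, and let $\Pi_\infty(J')$ be the complement of its zero section.

For $J'\in\{\OO,I\}$, blow up $\Pi(J)$ along the ideal generated by $J'J^{-1}\subseteq\OO_S$ and the ideal of the zero section. Let $W(J')$ be the resolution (R) of this blowup. The blowup does not change $\Pi_\infty(J)$. If $j$ generates $J$ and $j'$ is one of a set of local generators of $J'$, the chart of the blowup belonging to $j'/j$ has coordinate ring
$$\OO_S[J'/j'][t/j'].$$
These charts make up $\Pi_0(J')$. Both $\Pi_\infty(J)$ and $\Pi_0(J')$ are smooth, so they remain open in $W(J')$. We obtain inclusions
$$\Pi(J)\supseteq\Pi_\infty(J)\subseteq W(J')\supseteq\Pi_0(J')\subseteq\Pi(J').$$
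Every term contains $U\times\Gm$ and is good by (b) or (c). Since resolution commutes with open immersions, every term is a good family as $S$ varies.

Taking $J'=\OO$ and then $J'=I$ joins $\Pi(\OO)=S\times\Pone$ to $\Pi(I)$. The latter is the restriction to $X_S$ of the $\Pone$-bundle over $X$ defined by the invertible fractional ideal $(f_0,\ldots,f_r)\OO_X$. That bundle does not depend on $S$ and is good by (a).
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:contractible}]
By lemmas \ref{lem:poset} and \ref{lem:cobordism}, the simplicial set
$$M(D',D)=\colim_N\Mod(y_N;D'\times T_N,D\times T_N)$$
is weakly contractible for all $D'\subseteq D$ as above. Taking $D'=D=T\times\Gm^m$, with the second factor acting through the $\lambda_i$, shows that $\Mod^T_\infty(y)$ is nonempty. It remains to show that every map $f:\Gamma\to\Mod_\infty^T(y)$ from a finite ordered simplicial complex is null-homotopic. After replacing $y$ by some $y_N$, and $T$ by $T\times T_N$, we may assume that $f$ lands in $\Mod^T(y)$.

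Each vertex of $\Gamma$ gives a birational $\Gm$-action on $y$. For a simplex $\sigma$ the actions at its vertices commute, so the torus $D_\sigma=T\times\Gm^m\times\Gm^\sigma$ acts birationally on $y$. It acts regularly on the model $f(\sigma)$, and hence on the attracting sets of that model. Thus for $\tau\subseteq\sigma$ the map $f|_\tau$ lifts naturally to $M(D_\tau,D_\sigma)$.

Order the pairs of nonempty simplices $\tau\subseteq\sigma$ by setting $(\tau,\sigma)\leq(\tau',\sigma')$ when $\tau\subseteq\tau'\subseteq\sigma'\subseteq\sigma$. Enlarging the first torus and restricting the second makes $M(D_\tau,D_\sigma)$ a functor on this poset. With $D_\emptyset=T\times\Gm^m$ we have a diagram over $\Mod_\infty^T(y)$,
$$\hocolim_{(\tau,\sigma)}\tau\longrightarrow\hocolim_{(\tau,\sigma)}M(D_\tau,D_\sigma)\xleftarrow{\ \simeq\ }\hocolim_{(\tau,\sigma)}M(D_\emptyset,D_\sigma)\longrightarrow M(D_\emptyset,D_\emptyset).$$
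The backwards map is an equivalence because all values of both functors are contractible. The last term is contractible, so the map from the first term to $\Mod^T_\infty(y)$ is null-homotopic.

Finally, the first term is equivalent to $\Gamma$, because $(\tau,\sigma)\mapsto\tau$ is homotopy cofinal. Indeed, the subposet of pairs with $\tau\supseteq\tau_0$ is contracted by $(\tau,\sigma)\geq(\tau_0,\sigma)\leq(\tau_0,\tau_0)$.
\end{proof}

\begin{corollary}\label{cor:birational}
For every $m$, the map $|\hat R_{m,\bl}|\to R_m$ is a local equivalence.
\end{corollary}

\begin{proof}
Form the telescope of $|\C_{m,\bl}|\to\B_m$ along $-\times\Pone$. Its homotopy fibers have the form $\colim_N\Mod(y_N)$, with no torus acting. The map from any finite stage to this colimit factors through some $\Mod_\infty(y_N)$, by forgetting the torus. So the fibers are contractible, and our map is an equivalence after inverting $p$.
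\end{proof}

\section{Interiors}

We would like to deduce the corresponding statement for $Q_m$ by induction on dimension. This does not work, since the cobordisms of section \ref{sec:models} raise dimension. They do not raise complexity, so we keep track of the tori and induct on complexity instead. A variety may have several faces, all of the same complexity, so we begin with a change of basis which removes the proper ones.

Fix $m$. Let $A^T_\bl$ be the simplicial spectrum $n\mapsto\sus\C_{m,n}^T$ in which $d_0$ is the sum of all attracting sets. For trivial $T$ this is $\hat Q_{m,\bl}$.

Let $S$ be a cell with base $Y$, and let $Z$ be a face of $Y$. By lemma \ref{lem:faces}(1), $Z$ is smooth, closed, and stable under the $\mu_i$, so $S|_Z$ is again a cell. Define $\mathring A^T_\bl$ like $A^T_\bl$, except that
$$d_0S=\coprod_{Y_1}\ \coprod_{Z_1}S|_{Z_1}.$$
Here $Y_1$ ranges over the $\mu_1$-attracting sets of $Y$, and $Z_1$ ranges over the faces of $Y_1$ with $Z_1^\circ\subseteq Y^\circ$.

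\begin{lemma}\label{lem:interiors}
$\mathring A^T_\bl$ is a simplicial spectrum. There are simplicial maps
$$A_\bl^T\xrightarrow{\ \phi\ }\mathring A_\bl^T\xrightarrow{\ \rho\ }K(\V_m^T),\qquad\phi(S)=\coprod_ZS|_Z,\qquad\rho(S)=S|_{Y^\circ},$$
where $Z$ ranges over the faces of $Y$. Their composite is the forgetful map, and $\phi$ is a levelwise equivalence.
\end{lemma}

\begin{proof}
Let $Z$ be a face of $Y$. As $Y_1$ varies, the components of $Z\cap Y_1$ are the $\mu_1$-attracting sets of $Z$. By lemma \ref{lem:faces}(3) they are faces of $Y_1$, so $Z^\circ\cap Y_1$ is a union of interiors of faces of $Y_1$. In particular the $Z_1^\circ$ in the formula for $d_0$ partition $Y^\circ$, so $\rho$ commutes with $d_0$.

It also follows that each face $Z_1$ of each $Y_1$ determines a unique face $Z$ of $Y$ with $Z_1^\circ\subseteq Z^\circ$, and that $Z_1$ is a face of an attracting set of $Z$. Conversely every face of an attracting set of $Z$ is a face of some $Y_1$. This bijection says that $d_0\phi=\phi d_0$.

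The same bijection for $Y_1$ and $\mu_2$, together with lemma \ref{lem:refine}, shows that $d_0d_0S$ and $d_0d_1S$ are both indexed by those faces of $\mu_2$-attracting sets of $Y$ whose interiors lie in $Y^\circ$. The other simplicial identities are immediate.

The composite $\rho\phi$ is the forgetful map by lemma \ref{lem:faces}(2). Lastly, $\phi(S)$ is $S$ together with cells of smaller dimension, so $\phi$ is the identity on the layers of the dimension filtration.
\end{proof}

\begin{proposition}\label{prop:presentation}
For every $m$, the map $|\hat Q_{m,\bl}|\to Q_m$ becomes an equivalence after inverting $p-2$. In particular it is a local equivalence.
\end{proposition}

\begin{proof}
Let $C_N$ be the cofiber of $\rho:|\mathring A_\bl^{T_N}|\to K(\V_m^{T_N})$. By lemma \ref{lem:interiors} it is also the cofiber of the forgetful map from $|A_\bl^{T_N}|$. We must show that every element of $\pi_*C_0$ is killed by a power of $p-2$.

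The faces of $Y\times\Pone$ for $T_N\times\Gm$ are $Z\times\Pone$, $Z\times0$ and $Z\times\infty$, where $Z$ is a face of $Y$. So the product with $\Pone$ on $\mathring A_\bl$ and the product with $\Gm$ on $K(\V_m)$ commute with $\rho$, and define a map $s:C_N\to C_{N+1}$. Both products preserve complexity. We claim that $\colim_NC_N\simeq*$.

Filter both sides by the complexity of the base. Suppose that a term $Z_1$ in the formula for $d_0$ has $c(Z_1)=c(Y)$. Then its closure is a face of $Y$ which meets $Y^\circ$, so it is all of $Y$, and $Z_1$ is the dense attracting set. Conversely the dense attracting set does occur, since proper faces of $Y$ meet it in proper faces. Thus the $c$-th layer of $\mathring A^T_\bl$ is $\sus\C^T_{m,\bl}(c)$, where $\C^T_{m,\bl}(c)$ is the part of $\C^T_{m,\bl}$ lying over $\B^T_m(c)$.

The only face of $Y^\circ$ is $Y^\circ$ itself. By lemma \ref{lem:layers}, on the $c$-th layer $\rho$ is therefore obtained by applying $\sus$ to
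$$|\C_{m,\bl}^{T_N}(c)|\longrightarrow\B_m^{T_N}(c).$$
In the colimit over $N$ the homotopy fibers of this map are of the form $\Mod^T_\infty(y)$, which is contractible by proposition \ref{prop:contractible}. The filtration is exhaustive and begins at $c=0$, so the claim follows.

Let $u:C_N\to C_0$ be the map which forgets the torus on $A_\bl$ and on $K(\V_m)$. Let $\pi:C_N\to C_{N+1}$ be the product with $\Pone$, with its standard action, on $A_\bl$ and on $K(\V_m)$. Let $\iota:C_N\to C_{N+1}$ be the map which lets the new factor of the torus act trivially. The description of the faces of $Y\times\Pone$, and the matching decomposition $\Pone=\Gm\amalg\{0,\infty\}$, show that $\pi=s+2\iota$. Since $u\pi=pu$ and $u\iota=u$, we get $us=(p-2)u$.

If $x\in\pi_*C_0$ then $s^Nx=0$ for some $N$, by the claim. Hence $(p-2)^Nx=us^Nx=0$.
\end{proof}

\section{The cofiber}\label{sec:cofiber}

We now put the pieces together.

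\begin{proof}[Proof of theorem \ref{thm:main}]
Consider the zigzag
$$K(\V)/\LL\longrightarrow|Q_\bl|\longleftarrow|\hat Q_{\bl,\bl}|\simeq|\hat R_{\bl,\bl}|\longrightarrow|R_\bl|\longleftarrow\sus\B_\infty.$$
By propositions \ref{prop:towers} and \ref{prop:flip} all six spectra are local, and the outer maps and the middle map are equivalences. The other two maps are local equivalences by proposition \ref{prop:presentation} and corollary \ref{cor:birational}, so they are equivalences as well. The formula now follows from (\ref{eq:telescope}).

The groupoid $\PP_0$ of connected smooth projective varieties maps to the degree $0$ part of each term, and every map in the zigzag is compatible with this. This gives the statement about $\Aut(X)$.
\end{proof}

We end with two applications.

\subsection*{The annihilator of $\LL$.}

Taking homotopy groups of the cofiber sequence gives the following.

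\begin{corollary}
There is a long exact sequence
$$\cdots\longrightarrow K_n(\V)\xrightarrow{\ \LL\ }K_n(\V)\longrightarrow\bigoplus_{[X]\in SB}\pi_n^s\big(B\Bir_\infty(X)_+\big)\longrightarrow K_{n-1}(\V)\xrightarrow{\ \LL\ }\cdots.$$
In particular $K_0(\V)/(\LL)\cong\Z[SB]$, and
$$\ker\big(\LL:K_0(\V)\to K_0(\V)\big)\ \cong\ \coker\Big(K_1(\V)\longrightarrow\bigoplus_{[X]\in SB}\Bir_\infty(X)^{\mathrm{ab}}\Big).$$
\end{corollary}

\begin{proof}
Only the last formula needs comment. We have $\pi_1^s(BG_+)\cong\Z/2\oplus G^{\mathrm{ab}}$, where the first summand is generated by $\eta$ times the generator of $\pi_0$. The map from $K_0(\V)$ is surjective, so these summands lie in the image of $K_1(\V)$.
\end{proof}

\subsection*{Automorphism groups as summands.}

\begin{proof}[Proof of proposition \ref{prop:summand}]
Let $X$ and $X'$ be smooth and projective with no rational curves over $\bar k$. A rational map from a smooth variety to $X'$ is a morphism, since by Abhyankar's lemma a point of indeterminacy would give a rational curve in $X'$. So every rational map $X\times\A^a\dashrightarrow X'$ is a morphism, and it factors through $X$.

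It follows that a birational map $X\times\A^a\dashrightarrow X'\times\A^b$ covers a unique isomorphism $X\to X'$. Thus nonisomorphic varieties of this kind are not stably birational, and $\Aut(X)\to\Bir_\infty(X)$ has a retraction. By theorem \ref{thm:main}, these retractions split the map $\bigvee_X\sus B\Aut(X)\to K(\V)$.

In particular $\bigoplus_XH_n(\Aut(X);\Q)$ is a summand of $K_n(\V)\otimes\Q$. Now let $k=\mathbb C$, and let $E$ be one of the uncountably many elliptic curves without complex multiplication. Then $\Aut(E)=E(\mathbb C)\rtimes\{\pm1\}$, so
$$H_{2j}(\Aut(E);\Q)=\Lambda^{2j}(E(\mathbb C)\otimes\Q)\neq0.$$
For odd degrees, fix an abelian surface $A$ with endomorphism ring $\Z[\sqrt2]$. Then $\Aut(E\times A)=\Aut(E)\times\Aut(A)$, and $\Aut(A)=A(\mathbb C)\rtimes\Z[\sqrt2]^\times$ has $\Z$ as a retract. Hence $H_{2j+1}(\Aut(E\times A);\Q)\neq0$.
\end{proof}

\appendix

\section{Proofs of lemmas \ref{lem:layers} and \ref{lem:poset}}\label{app}

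\begin{proof}[Proof of lemma \ref{lem:layers}]
Let $\G_c$ be the groupoid of objects whose base has complexity at most $c$. By lemma \ref{lem:faces}(1) this condition is invariant under piecewise isomorphism. The cofiber of $K(\G_{c-1})\to K(\G_c)$ is the $K$-theory of the bar construction $n\mapsto\G_c\times\G_{c-1}^n$.

Let $\mathcal E$ be the category with the same objects as $\G_c$, whose morphisms are the piecewise embeddings with complement in $\G_{c-1}$. The $n$-th term of the bar construction is equivalent to the groupoid of chains of $n$ morphisms in $\mathcal E$. So the cofiber is $K(\mathcal E)$.

The base of an object of $\G_c$ has finitely many irreducible $T$-stable closed subvarieties of complexity $c$, namely the faces of its components of complexity $c$. Restricting to their generic points gives a symmetric monoidal functor from $\mathcal E$ to the free symmetric monoidal groupoid on $\B_m^T(c)$, or on the corresponding part of $\B(G)$. It is essentially surjective.

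Its comma categories are cofiltered. Given two objects with an identification at these generic points, the identification extends over dense $T$-stable open subsets of the interiors of the faces. The disjoint union of these open subsets maps to both objects in $\mathcal E$. Two parallel morphisms agree at the generic points, and so they agree on a subobject of the same form. By Quillen's Theorem A the functor is an equivalence on classifying spaces, and hence on $K$-theory.
\end{proof}

\begin{proof}[Proof of lemma \ref{lem:poset}]
For $S\in\M(y;D',D)$ let $\Wt(S)$ be the finite set of characters of $D$ which occur in the tangent spaces at $D$-fixed geometric points. Suppose that $\mu_0$ contracts $S$ onto a projective variety. Then $(S;\mu_0,\ldots,\mu_n)$ is a cell exactly when the sequence $\langle\chi,\mu_i\rangle$ is one-signed for every $\chi\in\Wt(S)$.

A map to the nerve of a poset is a weak equivalence if the preimage of each closed simplex is weakly contractible. So let $\mathsf X$ be the preimage of a chain $S_0\supseteq\cdots\supseteq S_q$. Choose $\nu$ contracting $S_0$ onto a projective variety; then $(S_0;\nu)$ is a vertex of $\mathsf X$. Let $f:\Gamma\to\mathsf X$ be a map from a finite ordered simplicial complex, with value $(S_v;\mu_v)$ at the vertex $v$. We will deform $f$ until it can be coned off to $(S_0;\nu)$.

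We use the following move. Suppose that we are given cocharacters $\mu'_v$ with this property: whenever $u$ is the first vertex of a simplex containing $v$, the numbers $\langle\chi,\mu_v\rangle$ and $\langle\chi,\mu_v'\rangle$ have the same sign for all $\chi\in\Wt(S_u)$. Then the $(S_v;\mu_v')$ define a map $\Gamma\to\mathsf X$. The standard triangulation of $\Gamma\times\Delta^1$ gives a homotopy from $f$ to this map, since all of the sequences which occur are one-signed.

First we replace each $\mu_v$ by $\mu_v+C\nu$, for a large integer $C$. To see that this is allowed, note that the fixed locus of $\mu_u$ on $S_u$ is projective, and so lies in $S_0^\nu$. Thus for $\chi\in\Wt(S_u)$ either $\langle\chi,\nu\rangle=0$, or both $\langle\chi,\nu\rangle$ and $\langle\chi,\mu_u\rangle$ are positive. In the second case $\langle\chi,\mu_v\rangle>0$ for every later vertex $v$ of the simplex. So no sign changes. After this move we have
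\begin{equation}\label{eq:positive}
\langle\chi,\nu\rangle>0\ \Longrightarrow\ \langle\chi,\mu_v\rangle>0\qquad\hbox{for all $v$ and all $\chi\in\Wt(S_0)$.}
\end{equation}

Next extend $v\mapsto\mu_v$ linearly to a function $x\mapsto\mu_x$ on $|\Gamma|$. Cut the simplices of $\Gamma$ into polyhedra along the loci $\langle\chi,\mu_x\rangle=0$, for $\chi\in\Wt(S_0)$. Let $\Gamma'$ be the barycentric subdivision of the result, with vertices ordered by increasing dimension of the polyhedra. For a vertex $x$ of $\Gamma'$ let $\ell(x)$ be the last vertex of the smallest simplex of $\Gamma$ containing $x$. Then $\ell:\Gamma'\to\Gamma$ is a simplicial map homotopic to the identity of $|\Gamma|$.

If $x$ lies in a simplex with first vertex $u$, then one-signedness shows that $\mu_x$ and $\mu_{\ell(x)}$ have the same signs on $\Wt(S_u)$. Rescale each $\mu_x$ to be integral. By our move, $f\ell$ is homotopic to the map $f'$ with value $(S_{\ell(x)};\mu_x)$ at $x$.

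For a simplex $(x_0,\ldots,x_n)$ of $\Gamma'$ and $\chi\in\Wt(S_0)$, the sequence $\langle\chi,\mu_{x_i}\rangle$ is one-signed by construction. We have $\langle\chi,\nu\rangle\geq0$, so by (\ref{eq:positive}) it remains one-signed when we put $\langle\chi,\nu\rangle$ in front. Thus $(S_0;\nu,\mu_{x_0},\ldots,\mu_{x_n})$ is a cell. The dense attracting set of $\mu_{x_0}$ in $S_0$ is $S_{\ell(x_0)}$, because this is an open subset which $\mu_{x_0}$ contracts onto a projective variety. These cells therefore extend $f'$ over the cone on $\Gamma'$.
\end{proof}

\end{document}
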